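\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\act}{\curvearrowright}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\fC}{\mathfrak C}
\newcommand{\F}{\mathbf F}
\newcommand{\N}{\mathbf N}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\sd}{\mathbin{\triangle}}
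\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Haagerup property for arbitrary wreath products]{Haagerup property for arbitrary permutational wreath products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterise the permutational restricted wreath products that have the Haagerup property.
For $\Ga$ nontrivial, $\oplus_X\Ga\rtimes\La$ has it if and only if $\Ga$ does and $\La$ acts properly on a median space with an equivariant locally finite family of convex subsets indexed by $X$.
The same statement with median graphs characterises the wreath products that act properly on a CAT(0) cube complex.
We also prove a conjecture of Cornulier on commensurated stabilisers, and we decide both properties for every orbit of Thompson's group $V$ in the Cantor space.
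\end{abstract}

\maketitle

\section{Introduction}

In 1979 Haagerup proved that the word length of a free group is conditionally negative definite \cite{Haagerup79}.
The geometric reason is that the distance in a tree counts the walls separating two points.
The general setting for this argument is that of median spaces, which include trees, the 1-skeleta of CAT(0) cube complexes, and real $L^1$-spaces.
In this article we use their convex subsets to determine when a permutational wreath product has the Haagerup property.

{\bf Haagerup property.}
A countable group has the Haagerup property when the constant function $1$ is a pointwise limit of positive definite functions that vanish at infinity \cite{AW81,CCJJV01}.
By a theorem of Chatterji, Dru\c{t}u and Haglund this happens exactly when the group acts properly on a median space \cite{CDH10}.
If we ask for a proper action on a median graph, or equivalently on a CAT(0) cube complex, we obtain the stronger {\it Property PW} \cite{Cornulier13}.
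Here and below, proper means metrically proper.

{\bf Wreath products.}
Given groups $\Ga,\La$ and a $\La$-set $X$ we write
$$\Ga\wr_X\La:=\oplus_X\Ga\rtimes\La$$
for the permutational restricted wreath product.
Suppose that $\Ga\neq\{e\}$ and $\La$ have the Haagerup property and that $X=\La/L$.
Cornulier, Stalder and Valette proved that $\Ga\wr_X\La$ has the Haagerup property when $L$ is trivial, and more generally when $X$ carries a proper invariant conditionally negative definite kernel \cite[Theorem 6.2]{CSV12}.
Chifan and Ioana showed that some condition on the action is needed: for $L$ normal, $\Ga\wr_X\La$ has the Haagerup property if and only if $\La/L$ does \cite{CI11}.
Cornulier then considered commensurated subgroups $L$, for which the quotient is replaced by a locally compact completion.
He proved that the Haagerup property of this completion is sufficient and conjectured that it is necessary \cite[Theorem 3.3 and Conjecture 3.6]{Cornulier19}.

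In all these results $L$ has finite orbits on $X$.
Brothier found an example of a very different kind.
Using Jones' representations he proved that $\Ga\wr_{\Q_2}V$ has the Haagerup property, where $V$ is Thompson's group and $\Q_2$ is the set of dyadic rationals of $[0,1)$ \cite{Brothier23}.
Both \cite{Brothier23} and \cite{Cornulier19} single out the general case as a difficult problem.

{\bf The criterion.}
We solve this problem with no assumption on the action.
There are two forms of the answer, one geometric and one probabilistic.

Let $\La$ act by isometries on a metric space.
A family $(C_x)_{x\in X}$ of nonempty subsets is {\it equivariant} if $\la C_x=C_{\la x}$ for all $\la,x$.
It is {\it locally finite} if each ball meets $C_x$ for only finitely many indices $x$.

We call the action $\La\act X$ {\it extensively Haagerup} if there is a sequence of random subsets $K_n\subset X$, with laws $\mu_n$, such that:
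\begin{enumerate}
\item[(H1)] $\|\la\mu_n-\mu_n\|\to0$ in total variation, for every $\la\in\La$;
\item[(H2)] $\mathbf P(x\in K_n)\to1$, for every $x\in X$;
\item[(H3)] for each $n$, the function $x\mapsto\mathbf P(x\in K_n)$ vanishes at infinity.
\end{enumerate}
If (H3) is replaced by the demand that $K_n$ be finite, we recover the extensively amenable actions of \cite{JMMS18}, hence the name.

\begin{letterthm}\label{THA}
Let $\Ga\neq\{e\}$ and $\La$ be countable groups and let $X$ be a nonempty countable $\La$-set.
The following assertions are equivalent.
\begin{enumerate}
\item The wreath product $\Ga\wr_X\La$ has the Haagerup property.
\item The group $\Ga$ has the Haagerup property, and $\La$ acts properly on a median space containing an equivariant locally finite family $(C_x)_{x\in X}$ of convex subsets.
\item The groups $\Ga,\La$ have the Haagerup property and $\La\act X$ is extensively Haagerup.
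\end{enumerate}
\end{letterthm}

In particular, the answer is the same for all nontrivial groups $\Ga$ with the Haagerup property.
For abelian $\Ga$, Cornulier and Tessera had translated the question into the existence of almost invariant measures on the Pontryagin dual of $\oplus_X\Ga$ whose Fourier transforms vanish at infinity on the whole group $\oplus_X\Ga$ \cite[Theorem 4]{CT11}.
Condition (H3) involves only one point of $X$ at a time, and it does not involve $\Ga$.

{\bf Cube complexes.}
Property PW passes to standard wreath products \cite{CSV12,Cornulier13,Genevois17}.
The exact analogue of Theorem \ref{THA} holds for it, although necessity requires a different proof.

\begin{letterthm}\label{THB}
Let $\Ga,\La,X$ be as in Theorem \ref{THA}.
Then $\Ga\wr_X\La$ has Property PW if and only if $\Ga$ does and $\La$ acts properly on a median graph containing an equivariant locally finite family $(C_x)_{x\in X}$ of convex subsets.
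\end{letterthm}

{\bf Commensurated stabilisers.}
Our method proves Cornulier's conjecture in its original locally compact form.
The terminology is recalled in Section \ref{sec:comm}.

\begin{letterthm}\label{THC}
Let $\Ga,\La$ be locally compact groups, $\Delta\neq\Ga$ a compact open subgroup of $\Ga$, and $X$ a $\La$-set with open stabilisers.
Assume that the semirestricted wreath product $\Ga\wr^\Delta_X\La$ has the Haagerup property.
If a point stabiliser $L$ is commensurated in $\La$, then the relative profinite completion of $(\La,L)$ has the Haagerup property.
\end{letterthm}

{\bf Wreath products using Thompson's group $V$.}
The set $\Q_2$ is one of the uncountably many orbits of $V$ in the Cantor space $\fC=\{0,1\}^\N$.
We treat all of them, including the twisted wreath products of \cite{Brothier23}, and we find that the two properties behave differently.

\begin{letterthm}\label{THD}
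Let $\Ga\neq\{e\}$ be a countable group and let $X$ be the $V$-orbit of a point $z\in\fC$.
\begin{enumerate}
\item If $\Ga$ has the Haagerup property, then so do $\Ga\wr_XV$ and the twisted wreath products $\Ga\wr^\theta_XV$ for all $\theta\in\Aut(\Ga)$.
\item The group $\Ga\wr_XV$ has Property PW if and only if $\Ga$ does and the sequence $z$ is eventually periodic.
\end{enumerate}
\end{letterthm}

{\bf New examples.}
The criterion applies to many other actions whose stabilisers are not commensurated.

\begin{letterthm}\label{THE}
Let $\Ga,\La,X$ be as in Theorem \ref{THA} and assume that $\Ga$ has the Haagerup property.
Then $\Ga\wr_X\La$ has the Haagerup property in each of the following cases.
\begin{enumerate}
\item The group $\La$ acts properly on a median space, $X=\La/L$, and $L$ preserves a convex subset lying within bounded distance of an $L$-orbit.
\item The group $\La$ has the Haagerup property and $\La\act X$ is extensively amenable.
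\item The set $X$ is a finitely generated free group $\F$, and $\La=\F\times\F$ acts by left and right multiplication.
\end{enumerate}
\end{letterthm}

The first case covers all finitely generated subgroups of finitely generated virtually free groups, and all quasiconvex subgroups of cocompactly cubulated hyperbolic groups by \cite{Haglund08,SW15}.
Applied to each orbit, it shows that $\Ga\wr_{\Z^2}\mathrm{SL}_2(\Z)$ has the Haagerup property, whereas $\Z^2\rtimes\mathrm{SL}_2(\Z)$ does not.
The second case covers actions of finitely generated groups with recurrent Schreier graphs \cite{JNS16,JMMS18}.

{\bf Proof of the main results.}
Everything goes through one object, which we call a {\it depth measure}.
It is a measure on the nonempty subsets of $X$, usually infinite, which each element of $\La$ changes by a finite amount.
The depth of a point is the mass of the subsets containing it.

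Step one: we show that the depth can be made to tend to infinity exactly when the convex subsets, or the random subsets, of Theorem \ref{THA} exist.

Step two: from such a measure we build a proper action of the wreath product.
This adapts the wall construction of \cite{CSV12}.
There $X$ is made of points of a space with walls, which forces the stabilisers to be commensurated.
Convex subsets impose no such restriction.

Step three: we recover a depth measure from any proper action of the wreath product, using only the commuting copies of a single element of $\Ga$.
For the Haagerup property this is a spectral argument in the spirit of \cite{CI11,CT11}.
For Property PW the measure must take integer values, so we replace spectral theory by a study of the commensurated subsets of abelian groups.

Section \ref{sec:prelim} collects facts on median spaces and measures, and Section \ref{sec:depth} introduces depth measures.
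Theorems \ref{THA} and \ref{THC} are proved in Section \ref{sec:H} and Theorem \ref{THB} in Section \ref{sec:PW}.
Sections \ref{sec:V} and \ref{sec:ex} contain the proofs of Theorems \ref{THD} and \ref{THE}.

\section{Preliminaries}\label{sec:prelim}

Groups and the index set $X$ are countable and discrete, except in Lemma \ref{lem:spectral} and Section \ref{sec:comm}.
For $\ga\in\Ga$ and $x\in X$ we write $\ga_x\in\oplus_X\Ga$ for the map equal to $\ga$ at $x$ and to $e$ elsewhere.
Thus $\la\ga_x\la^{-1}=\ga_{\la x}$.
A nonnegative function on a set is {\it proper} if its sublevel sets are finite.
An isometric action is {\it proper} if $g\mapsto d(o,go)$ is proper for some point $o$.

\subsection{Median spaces}

In a metric space $M$, the {\it interval} $I(p,q)$ is the set of points $r$ with $d(p,r)+d(r,q)=d(p,q)$.
The space is {\it median} if for all $p,q,r$ the intervals $I(p,q)$, $I(q,r)$, $I(r,p)$ have exactly one common point $m(p,q,r)$.
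A {\it median graph} is a connected graph, not necessarily locally finite, whose vertex set is median for the graph metric.
Both classes are stable under finite products with the $\ell^1$-metric.
They are also stable under restricted powers $\oplus_XM$, made of the maps $X\to M$ equal to a base point outside a finite set.

A subset is {\it convex} if it is nonempty and contains the interval between any two of its points.
A {\it wall} is a partition of $M$ into two convex subsets.
We write $W(p|q)$ for the set of walls separating $p$ from $q$.
We use the following known results.

\begin{theorem}\label{theo:known}
\begin{enumerate}
\item A countable group has the Haagerup property if and only if it acts properly on a median space \cite{CDH10}.
\item The walls of a median space carry an isometry-invariant measure for which each $W(p|q)$ is measurable of mass $d(p,q)$ \cite[Theorem 5.1]{CDH10}. In a median graph the counting measure has this property.
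\item A countable group $G$ acts properly on a median graph if and only if there are a $G$-set $\Omega$ and a subset $A\subset\Omega$ such that $g\mapsto|A\sd gA|$ is finite and proper, see \cite{Cornulier13}.
\end{enumerate}
\end{theorem}

\subsection{Spaces of measures}

All measures are positive.
Let $\nu,\nu'$ be $\sigma$-finite measures with densities $f,f'$ with respect to a third one $\rho$.
We put
$$\|\nu-\nu'\|=\int|f-f'|\,d\rho\in[0,\infty],$$
which does not depend on $\rho$.
A $\sigma$-finite measure is {\it integral} if it is a countable sum of Dirac masses.

\begin{lemma}\label{lem:median}
Let a group $G$ act by Borel automorphisms on a standard Borel space, and let $\nu$ be a $\sigma$-finite measure with $\|g\nu-\nu\|<\infty$ for all $g\in G$.
The $\sigma$-finite measures at finite distance from $\nu$ form a median space $M(\nu)$ on which $G$ acts by isometries.
If $\eta\in I(\eta_1,\eta_2)$, then $\eta\leq\eta_1+\eta_2$.
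If $\nu$ is integral, then the integral elements of $M(\nu)$ form a $G$-invariant median graph $M_\N(\nu)$.
\end{lemma}

\begin{proof}
Finitely many measures have densities with respect to their sum.
We have $\eta\in I(\eta_1,\eta_2)$ exactly when the density of $\eta$ lies almost everywhere between those of $\eta_1$ and $\eta_2$.
Hence three measures have a unique median, given by the middle value of their densities.
This operation preserves integrality.
Two integral measures at distance $k$ are joined by $k$ steps, each adding or removing one Dirac mass, so the metric of $M_\N(\nu)$ is a graph metric.
\end{proof}

For probability measures we also use the Hellinger affinity $\aff(\mu,\mu')=\int\sqrt{ff'}\,d\rho$, which is a positive definite kernel.
The inequality $\sqrt{ff'}\geq\min(f,f')$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:aff}
1-\tfrac12\|\mu-\mu'\|\leq\aff(\mu,\mu')\leq1-\tfrac18\|\mu-\mu'\|^2.
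\end{equation}

\subsection{Random subsets}

Let $\cP(X)=\{0,1\}^X$ be the compact space of subsets of $X$, and let $\cP^*(X)$ be the subspace of nonempty ones.
For $x\in X$ consider the clopen set
$$[x]:=\{S\subset X:\ x\in S\}.$$
If a random subset $K$ has law $\mu$, then $\mathbf P(x\in K)=\mu[x]$.
Write $\mu\sqcap\mu'$ for the law of the intersection of two independent random subsets with laws $\mu$ and $\mu'$.
We have
\begin{equation}\label{eq:cap}
\begin{gathered}
(\mu\sqcap\mu')[x]=\mu[x]\,\mu'[x],\\
\|\la(\mu\sqcap\mu')-\mu\sqcap\mu'\|\leq\|\la\mu-\mu\|+\|\la\mu'-\mu'\|.
\end{gathered}
\end{equation}

\begin{remark}\label{rem:orbits}
An action is extensively Haagerup if and only if its restriction to each orbit is.
In one direction, intersect $K_n$ with the orbit.
In the other, enumerate the orbits and let $K_n$ be a union of independent random subsets of the first $n$ orbits, each taken far enough along its sequence.
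\end{remark}

\section{Depth measures}\label{sec:depth}

Fix an action $\La\act X$.

\begin{definition}
A {\it depth measure} is a Borel measure $\nu$ on $\cP^*(X)$ such that
$$\nu[x]<\infty\ \text{ for all }x\in X\quad\text{and}\quad\|\la\nu-\nu\|<\infty\ \text{ for all }\la\in\La.$$
The first condition makes $\nu$ $\sigma$-finite.
We say that $\nu$ is {\it proper} if the function $x\mapsto\nu[x]$ is proper.
\end{definition}

For example, let $\Z$ act on itself and put a Dirac mass on each of the half-lines $[k,\infty)$ and $(-\infty,-k]$, $k\geq1$.
This is an integral depth measure with $\nu[x]=|x|$.

\subsection{Depth measures and convex subsets}

\begin{proposition}\label{prop:convex}
There is a proper depth measure (resp.~a proper integral depth measure) if and only if $\La$ acts by isometries on a median space (resp.~a median graph) containing an equivariant locally finite family $(C_x)_{x\in X}$ of convex subsets.
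In that case the action can be chosen proper, provided that $\La$ has the Haagerup property (resp.~Property PW).
\end{proposition}

\begin{proof}
Let $\nu$ be a proper depth measure.
Inside $M=M(\nu)$, or $M=M_\N(\nu)$ in the integral case, set
$$C_x:=\{\eta\in M:\ \eta[x]=0\}.$$
This family is equivariant.
The restriction of $\nu$ to the complement of $[x]$ belongs to $C_x$, and $d(\nu,C_x)=\nu[x]$.
So the family is locally finite, and each $C_x$ is convex by Lemma \ref{lem:median}.
If $\La$ acts properly on a median space or graph $M_\La$, then the subsets $C_x\times M_\La$ of $M\times M_\La$ give the last assertion.

Conversely, consider such a family in a median space $M$ with base point $o$.
To avoid measurability issues, replace $M$ by the smallest $\La$-invariant subset that is closed under medians and contains $o$ and a chosen point of each $C_x$.
This is a countable median space, and the traces of the $C_x$ form a family with the same properties.
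In the graph case we skip this reduction and use the counting measure on walls.

For $p\in M$ let
$$W(p|C_x):=\bigcap_{c\in C_x}W(p|c).$$
Convexity of the two sides of a wall gives
$$W(p|c)\cap W(p|c')=W(p|m(p,c,c')),$$
and $m(p,c,c')\in C_x$ when $c,c'\in C_x$.
The intersection defining $W(p|C_x)$ is therefore directed, so its mass is $d(p,C_x)$.

Associate to a wall $w$ the set
$$S_p(w):=\{x\in X:\ w\in W(p|C_x)\}.$$
Push the measure on walls forward by $S_p$ and restrict it to $\cP^*(X)$.
We obtain a measure $\nu_p$ with $\nu_p[x]=d(p,C_x)$ and $\la\nu_p=\nu_{\la p}$.
The maps $S_p$ and $S_q$ agree outside $W(p|q)$, so $\|\nu_p-\nu_q\|\leq2d(p,q)$.
Hence $\nu_o$ is a proper depth measure, and it is integral in the graph case.
\end{proof}

\subsection{Depth measures and random subsets}

The next proposition also shows that (H3) can be weakened considerably.

\begin{proposition}\label{prop:random}
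The following assertions are equivalent.
\begin{enumerate}
\item There is a proper depth measure.
\item The action is extensively Haagerup.
\item There are probability measures $\mu_n$ on $\cP(X)$ satisfying (H1), (H2), and $\limsup_{x\to\infty}\mu_n[x]\leq1/2$ for each $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) implies (2).
Let $\nu$ be a proper depth measure.
Consider a Poisson point process on $\cP^*(X)$ of intensity $\nu/n$.
Let $K_n$ be the set of elements of $X$ that belong to no set of the process, and let $\mu_n$ be its law.
Then $\mu_n[x]=\exp(-\nu[x]/n)$, which gives (H2) and (H3).

The law $\la\mu_n$ is obtained in the same way from $\la\nu$.
Realise each of the two processes as the union of a common process of intensity $(\nu\wedge\la\nu)/n$ and an independent remainder.
The intensities of the two remainders have total mass $\|\la\nu-\nu\|/n$, and the random subsets coincide when both remainders are empty.
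Thus $\|\la\mu_n-\mu_n\|\leq2\|\la\nu-\nu\|/n$, which gives (H1).

It is clear that (2) implies (3).

(3) implies (1).
We sum along a subsequence, as in \cite{AW81}.
Since $\La$ and $X$ are countable, we may assume that
$$\sum_n\|\la\mu_n-\mu_n\|<\infty\quad\text{and}\quad\sum_n(1-\mu_n[x])<\infty$$
for all $\la$ and $x$.
Let $\nu_n$ be the image of $\mu_n$ under $K\mapsto X\setminus K$, restricted to $\cP^*(X)$.
Then $\nu=\sum_n\nu_n$ is a depth measure with $\nu[x]=\sum_n(1-\mu_n[x])$.
Given $k$, all but finitely many $x$ satisfy $\mu_n[x]\leq2/3$ for $n=1,\dots,k$, and thus $\nu[x]\geq k/3$.
So $\nu$ is proper.
\end{proof}

\section{Haagerup property for wreath products}\label{sec:H}

\subsection{Construction of proper actions}

\begin{proposition}\label{prop:suff}
Assume that $\Ga,\La$ have the Haagerup property (resp.~Property PW) and that there is a proper depth measure (resp.~a proper integral depth measure) $\nu$.
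Then $G=\Ga\wr_X\La$ has the Haagerup property (resp.~Property PW).
\end{proposition}

\begin{proof}
For $a\in\oplus_X\Ga$ and $S\subset X$, let $a|_S$ be equal to $a$ on $S$ and to $e$ elsewhere.
Consider the standard Borel space
$$Z:=\{(S,u)\in\cP^*(X)\times\oplus_X\Ga:\ \supp(u)\subset S\}.$$
The map $a\mapsto a|_S$ is a group morphism and $\la\cdot(a|_S)=(\la\cdot a)|_{\la S}$.
Hence the formulas
$$a\cdot(S,u)=(S,a|_S\,u),\qquad\la\cdot(S,u)=(\la S,\la\cdot u)$$
define a Borel action of $G$ on $Z$.

Let $\tilde\nu$ be the image of $\nu$ under $S\mapsto(S,e)$.
Then $\|\la\tilde\nu-\tilde\nu\|=\|\la\nu-\nu\|$.
The measures $a\tilde\nu$ and $\tilde\nu$ agree over the sets $S$ that miss $\supp(a)$, and they are mutually singular over the other sets.
Therefore
\begin{equation}\label{eq:lamp}
\|a\tilde\nu-\tilde\nu\|=2\,\nu\Big(\bigcup_{x\in\supp(a)}[x]\Big)<\infty.
\end{equation}
By Lemma \ref{lem:median}, $G$ acts on the median space $M=M(\tilde\nu)$.
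In the integral case take $M=M_\N(\tilde\nu)$ instead.

Choose proper actions of $\Ga$ and $\La$ on pointed median spaces (resp.~graphs) $M_\Ga$ and $M_\La$.
Then $G$ acts on
$$M\times\oplus_XM_\Ga\times M_\La,$$
where $M$ is pointed at $\tilde\nu$.
Fix $R>0$ and suppose that $a\la\in G$ moves the base point by at most $R$.
The third factor confines $\la$ to a finite set $F$.
The first factor then gives
$$\|a\tilde\nu-\tilde\nu\|\leq R+\max_{\la'\in F}\|\la'\nu-\nu\|.$$
By \eqref{eq:lamp} and the properness of $\nu$, the support of $a$ lies in a fixed finite subset of $X$.
Finally, the second factor confines the values of $a$ to a finite subset of $\Ga$.
The action is thus proper, and Theorem \ref{theo:known} concludes the proof.
\end{proof}

\subsection{From positive definite functions to random subsets}

In the next lemma the groups and the set $X$ may be uncountable.

\begin{lemma}\label{lem:spectral}
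Let $\ga\in\Ga$ and let $\varphi$ be a positive definite function on $\Ga\wr_X\La$ with $\varphi(e)=1$.
There is a Radon probability measure $\mu$ on $\cP(X)$ such that
$$\mu[x]=\frac{1+\re\varphi(\ga_x)}2\quad\text{and}\quad\|\la\mu-\mu\|\leq2\sqrt{2-2\re\varphi(\la)}$$
for all $x\in X$ and $\la\in\La$.
\end{lemma}

\begin{proof}
Write $\varphi(g)=\langle\pi(g)\xi,\xi\rangle$ with $\pi$ a unitary representation and $\xi$ a unit vector.
The operators
$$p_x:=\tfrac12+\tfrac14\big(\pi(\ga_x)+\pi(\ga_x)^*\big)$$
commute with each other.
They satisfy $0\leq p_x\leq1$ and $\pi(\la)p_x\pi(\la)^*=p_{\la x}$.
For finite sets $T\subset E\subset X$, send the indicator function of $\{K:\ K\cap E=T\}$ to the positive operator
$$\prod_{x\in T}p_x\prod_{x\in E\setminus T}(1-p_x).$$
These assignments are compatible when $E$ grows.
They define a unital positive linear map $\Phi$ on the locally constant real functions on $\cP(X)$.
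Such a map is contractive, so it extends to all continuous real functions.

Define $\mu$ by $\mu(f)=\langle\Phi(f)\xi,\xi\rangle$.
The formula for $\mu[x]$ is clear.
Moreover, $(\la\mu)(f)=\langle\Phi(f)\pi(\la)\xi,\pi(\la)\xi\rangle$, and thus $\|\la\mu-\mu\|\leq2\|\pi(\la)\xi-\xi\|$.
\end{proof}

\subsection{End of the proof of Theorem \ref{THA}}

Assertions (2) and (3) are equivalent by Theorem \ref{theo:known} and Propositions \ref{prop:convex} and \ref{prop:random}.
They provide a proper depth measure, so they imply (1) by Proposition \ref{prop:suff}.

Assume (1).
The subgroups $\Ga$ and $\La$ have the Haagerup property.
Fix $\ga\neq e$ in $\Ga$ and normalised positive definite functions $\varphi_n$ on $\Ga\wr_X\La$ that vanish at infinity and tend to $1$ pointwise.
The measures $\mu_n$ given by Lemma \ref{lem:spectral} satisfy (H1) and (H2).
The elements $\ga_x$ are pairwise distinct, so $\mu_n[x]\to1/2$ as $x\to\infty$.
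By Proposition \ref{prop:random} the action is extensively Haagerup, which is (3). \qed

\subsection{Commensurated stabilisers}\label{sec:comm}

We recall the setting of \cite{Cornulier19}, with $\Ga,\Delta,\La,X$ as in Theorem \ref{THC}.
The {\it semirestricted wreath product} $\Ga\wr_X^\Delta\La$ consists of the elements $a\la$ of $\Ga^X\rtimes\La$ such that $a(x)\in\Delta$ for all but finitely many $x$.
It is locally compact, and $\Delta^X\rtimes\La$ is an open subgroup.
For locally compact groups, the functions in the definition of the Haagerup property are continuous and converge uniformly on compact sets.

Let $L$ be the stabiliser of $x_0\in X$ and let $Y=\La x_0$.
The subgroup $L$ is {\it commensurated} if its orbits in $Y$ are finite.
In that case the closure $G$ of the image of $\La$ in $\Sym(Y)$ is locally compact, and the stabiliser $U$ of $x_0$ in $G$ is compact and open.
The group $G$ is the quotient of the relative profinite completion of $(\La,L)$ by a compact normal subgroup \cite[Section 3.2]{Cornulier19}.
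It therefore suffices to prove that $G$ has the Haagerup property.

\begin{proof}[Proof of Theorem \ref{THC}]
We denote elements of $\La$ and their images in $G$ by the same letters.
Fix $0<\ep<1/2$ and a compact subset of $G$.
The latter is contained in $FU$ for some finite $F\subset\La$.
For $\la\in F$, the subgroup $U_\la=U\cap\la U\la^{-1}$ is open and has finite index in both $U$ and $\la U\la^{-1}$.
By density, each of its right cosets in these two groups contains an element of $\La$.
Let $F'\subset\La$ be a finite set containing $F$ and one such element for each of these cosets.

{\bf A random subset.}
Choose $\ga\in\Ga\setminus\Delta$.
The elements $\ga_y$, $y\in Y$, lie in distinct cosets of the open subgroup $\Delta^X\rtimes\La$, so they tend to infinity.
Apply Lemma \ref{lem:spectral} to the abstract subgroup $\Ga\wr_Y\La$.
For each $k\geq1$ we obtain a probability measure $\mu_k$ on $\cP(Y)$ such that $\limsup_{y\to\infty}\mu_k[y]\leq1/2$ and
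$$\mu_k[x_0]\geq1-2^{-k}\ep,\qquad\|\la\mu_k-\mu_k\|\leq2^{-k}\ep\ \text{ for }\la\in F'.$$
Let $\mu$ be a weak* accumulation point of the sequence $\mu_1\sqcap\dots\sqcap\mu_k$.
By \eqref{eq:cap}, the function $\mu[y]=\prod_k\mu_k[y]$ vanishes at infinity and $\mu[x_0]\geq1-\ep$.
Since the norm is weak* lower semicontinuous, $\|\la\mu-\mu\|\leq\ep$ for $\la\in F'$.

{\bf Averaging.}
For a compact subgroup $H$ of $G$, let $E_H$ be the contraction of measures given by averaging over $H$.
Put $\bar\mu=E_U\mu$.
We have $\bar\mu[x_0]=\mu[x_0]$.
The function $\bar\mu[y]$ vanishes at infinity because the $U$-orbits are finite.

Let $\la\in F$.
Both $E_U\mu$ and $E_{\la U\la^{-1}}\mu$ are averages of measures $E_{U_\la}(t\mu)$ with $t\in F'$.
Hence both are within $\ep$ of $E_{U_\la}\mu$.
Since $\la\bar\mu=E_{\la U\la^{-1}}(\la\mu)$, we obtain $\|\la\bar\mu-\bar\mu\|\leq3\ep$.

{\bf Conditioning.}
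Let $\eta$ be the measure $\bar\mu$ conditioned on $[x_0]$.
It is $U$-invariant and $\|\eta-\bar\mu\|\leq2\ep$.
So $\|g\eta-\eta\|\leq7\ep$ for $g\in FU$.
The function
$$\psi(g):=\aff(g\eta,\eta)$$
is positive definite on $G$, and it is continuous since it is right $U$-invariant.
By \eqref{eq:aff} we have $\psi\geq1-4\ep$ on $FU$.
The measure $g\eta$ is carried by $[gx_0]$, so the Cauchy--Schwarz inequality gives
$$\psi(g)^2\leq\eta[gx_0]\leq2\bar\mu[gx_0].$$
As $U$ is compact, $\psi$ vanishes at infinity on $G$.
Thus $G$ has the Haagerup property.
\end{proof}

\section{Property PW for wreath products}\label{sec:PW}

Propositions \ref{prop:convex} and \ref{prop:suff} prove that the condition of Theorem \ref{THB} is sufficient.
For the converse we start from a set $A$ as in Theorem \ref{theo:known}(3), and we look for an integral depth measure with $\nu[x]=|A\sd\ga_xA|$.
The level sets of this function are natural candidates for the atoms of $\nu$.
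However, changing $A$ at a single point may change infinitely many of them.
We fix this by working in one orbit of an abelian group at a time and cutting each level set into three pieces.

\subsection{Commensurated subsets of an abelian group}\label{sec:abelian}

Let $N$ be an abelian group acting simply transitively on a set $O$.
Let $B\subset O$ be {\it commensurated}, meaning that
$$f_B(n):=|B\sd nB|=|\{\omega\in O:\ 1_B(\omega)\neq1_B(n\omega)\}|$$
is finite for all $n\in N$.
Call $B$ {\it split} if both $B$ and $O\setminus B$ are infinite.

\begin{lemma}\label{lem:far}
\begin{enumerate}
\item If $E\subset O$ is finite, then $1_B$ is constant on $nE$ for all but finitely many $n\in N$.
\item If $B$ is split, then $f_B$ is proper on $N$. Otherwise $f_B$ is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
Proof of (1).
Take two points $\omega$ and $n'\omega$ of $E$.
Since $N$ is abelian, $1_B(n\omega)\neq1_B(nn'\omega)$ means that $n\omega$ belongs to the finite set $B\sd n'^{-1}B$.
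This holds for finitely many $n$.

Proof of (2).
If $B$ is split, take a set $E$ with $k$ points in $B$ and $k$ points outside $B$.
Whenever $1_B$ is constant on $nE$ we have $f_B(n)\geq k$, so $f_B$ is proper by (1).
The other case follows from $f_B\leq2\min(|B|,|O\setminus B|)$.
\end{proof}

We now define a {\it type} $\tau_B:N\to\{0,1,2\}$.
If $B$ is not split, put $\tau_B=0$.
If $B$ is split, let $E_B$ be the union of the sets $B\sd nB$ over all $n$ at which $f_B$ takes its least positive value.
This set is finite and nonempty by Lemma \ref{lem:far}.
Put
$$\tau_B(n):=\max_{\omega\in E_B}\big(1_B(n\omega)+1_B(n^{-1}\omega)\big).$$
In both cases define
$$N_B(j,k):=\{n\in N:\ \tau_B(n)=j,\ f_B(n)\geq k\}$$
for $j\in\{0,1,2\}$ and $k\geq1$.
Each $n$ belongs to exactly $f_B(n)$ members of this family.
Note that the construction involves no choice of base point.

\begin{lemma}\label{lem:levels}
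If $B\sd B'$ is finite, then the nonempty members of the families $(N_B(j,k))_{j,k}$ and $(N_{B'}(j,k))_{j,k}$, counted with multiplicity, coincide after removing finitely many from each.
\end{lemma}

\begin{proof}
If $B$ is not split, then neither is $B'$, and both families have finitely many nonempty members.
Assume that $B$ is split.
It suffices to treat the case $B'=B\sqcup\{\omega\}$.

Put $E=E_B\cup E_{B'}\cup\{\omega\}$.
By Lemma \ref{lem:far} there is a finite set $N_0\subset N$ such that, for $n\notin N_0$, the function $1_B$ is constant on each of $nE$ and $n^{-1}E$, and neither set contains $\omega$.
For such $n$ we have $n\neq e$ and
$$\tau_B(n)=\tau_{B'}(n)=1_B(n\omega)+1_B(n^{-1}\omega).$$
In the count defining $f_B(n)$, passing from $B$ to $B'$ affects only the two distinct points $\omega$ and $n^{-1}\omega$.
Their contributions change by $1-2\cdot1_B(n\omega)$ and $1-2\cdot1_B(n^{-1}\omega)$ respectively.
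Hence
$$f_{B'}(n)=f_B(n)+2-2\tau_B(n)\quad\text{for all }n\notin N_0.$$
If $k-2$ is positive and exceeds all values of $f_B$ and $f_{B'}$ on $N_0$, we deduce that
$$N_B(j,k)=N_{B'}(j,k+2-2j)\quad\text{for }j=0,1,2.$$
This matches all but finitely many members of the two families.
\end{proof}

\subsection{End of the proof of Theorem \ref{THB}}

Assume that $\Ga\wr_X\La$ has Property PW.
Then so do its subgroups $\Ga$ and $\La$.
Take $A\subset\Omega$ as in Theorem \ref{theo:known}(3) and fix $\ga\neq e$ in $\Ga$.
The subgroup $\oplus_X\langle\ga\rangle$ is abelian and normalised by $\La$, so $\La$ permutes its orbits in $\Omega$.

Let $O$ be such an orbit.
The image $N$ of $\oplus_X\langle\ga\rangle$ in $\Sym(O)$ is abelian and transitive, hence simply transitive.
Given a commensurated subset $B\subset O$, let $S_{O,B}(j,k)$ be the set of $x\in X$ such that the image of $\ga_x$ lies in $N_B(j,k)$.
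Define
$$\nu_{O,B}:=\sum_{j,k}\delta_{S_{O,B}(j,k)},$$
where empty sets are omitted.
We have the following properties.
\begin{enumerate}
\item $\nu_{O,B}[x]=|B\sd\ga_xB|$ for all $x\in X$.
\item $\la\nu_{O,B}=\nu_{\la O,\la B}$ for all $\la\in\La$, since $\la\ga_x\la^{-1}=\ga_{\la x}$ and no choice was made.
\item $\|\nu_{O,B}-\nu_{O,B'}\|<\infty$ when $B\sd B'$ is finite, by Lemma \ref{lem:levels}.
\end{enumerate}

Put $\nu:=\sum_O\nu_{O,A\cap O}$.
By (1) we have $\nu[x]=|A\sd\ga_xA|$, which is a finite and proper function of $x$.
In particular, $\nu$ is a countable sum of Dirac masses.
By (2) we have $\la\nu=\sum_O\nu_{O,\la A\cap O}$.
The finite set $A\sd\la A$ meets finitely many orbits, so $\|\la\nu-\nu\|<\infty$ by (3).
Thus $\nu$ is a proper integral depth measure, and Proposition \ref{prop:convex} finishes the proof. \qed

\medskip
We deduce a cubical version of the theorem of Chifan and Ioana.

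\begin{corollary}
Let $\Ga\neq\{e\}$ and let $L$ be a normal subgroup of $\La$.
Then $\Ga\wr_{\La/L}\La$ has Property PW if and only if $\Ga$, $\La$ and $\La/L$ do.
\end{corollary}

\begin{proof}
By the above, it suffices to show that $\La/L$ has Property PW exactly when there is a proper integral depth measure $\nu$.
Given $\nu$, the group $\La/L$ acts on $M_\N(\nu)$.
This action is proper because $\nu[\la x_0]\leq\nu[x_0]+\|\la\nu-\nu\|$, where $x_0=L$.
Conversely, apply Proposition \ref{prop:convex} to the singletons $\{\la o\}$ in a proper action of $\La/L$ on a median graph.
\end{proof}

\section{Wreath products over the orbits of Thompson's group $V$}\label{sec:V}

\subsection{The action on the Cantor space}

Words are finite sequences of $0$'s and $1$'s, the empty word included, and juxtaposition denotes concatenation.
An element $v\in V$ is given by two partitions of $\fC$ into cylinders $w_1\fC,\dots,w_l\fC$ and $w'_1\fC,\dots,w'_l\fC$, and by the rule $v(w_iy)=w_i'y$.
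We put $c(v,x)=|w_i|-|w_i'|$ for $x\in w_i\fC$, which is the logarithm in base $2$ of the slope of $v$ at $x$.
The twisted wreath product $\Ga\wr_X^\theta V$ is the semidirect product defined by
$$(v\cdot a)(vx)=\theta^{c(v,x)}(a(x)).$$
The group $V$ is infinite, simple and finitely generated \cite{CFP96}.
It has Property PW by work of Farley \cite{Farley03,Farley05}.

Let $\sigma$ be the shift, which erases the first letter.
Fix $z\in\fC$ and put
$$R:=\{\sigma^kz:\ k\geq0\}.$$
The orbit of $z$ is $X=\{wy:\ w\text{ a word},\ y\in R\}$.
The set $R$ is finite if $z$ is eventually periodic, and otherwise the points $\sigma^kz$ are pairwise distinct.
For $x\in X$ let $r(x)$ be the least $k\geq0$ with $\sigma^kx\in R$.

\subsection{Haagerup property}

{\bf A depth measure.}
The set $X\setminus R$ is nonempty.
Following the pattern of Farley's cocycle, define
$$\nu_0:=\sum_w\delta_{w(X\setminus R)},$$
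where $w$ runs over all words.
For $v$ as above, $w_iw\mapsto w_i'w$ is a bijection between two cofinite sets of words, so $\|v\nu_0-\nu_0\|<\infty$.
Since $\sigma R\subset R$, we have
$$\nu_0[x]=|\{k\geq0:\ \sigma^kx\notin R\}|=r(x).$$
Thus $\nu_0$ is an integral depth measure.

If $z$ is eventually periodic, then $R$ is finite and $r$ is proper.
By Proposition \ref{prop:suff}, $\Ga\wr_XV$ then inherits both the Haagerup property and Property PW from $\Ga$.

{\bf The aperiodic case.}
Assume that $z$ is not eventually periodic.
Define $h(x)\geq0$ by $\sigma^{r(x)}x=\sigma^{h(x)}z$.
At most $2^{m+1}(k+1)$ points satisfy both $r(x)\leq m$ and $h(x)\leq k$.
The measure $\nu_0$ takes care of $r$.
For $h$ we use slowly varying product measures, an idea taken from \cite{JNS16}.

We have $h(\sigma x)=h(x)$ if $x\notin R$, and $h(\sigma x)=h(x)+1$ if $x\in R$.
Let $v\in V$ be defined by words of length at most $m$.
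Comparing $x=w_iy$ and $vx=w_i'y$ with $y$, we obtain
\begin{equation}\label{eq:h}
|h(vx)-h(x)|\leq m,\quad\text{and}\quad h(vx)=h(x)\ \text{ if }r(x)>m.
\end{equation}
Put $\alpha_n(x)=\frac\pi2\min(1,h(x)/n)$.
Let $\mu_n'$ be the law of the random subset containing each $x$ independently with probability $\cos^2\alpha_n(x)$.
By \eqref{eq:h}, the difference $\alpha_n(vx)-\alpha_n(x)$ has absolute value at most $\pi m/(2n)$.
It vanishes unless $r(x)\leq m$ and $h(x)\leq n+m$.
Therefore
\begin{align*}
\aff(v\mu_n',\mu_n')&=\prod_{x\in X}\cos\big(\alpha_n(vx)-\alpha_n(x)\big)\\
&\geq1-2^m(n+m+1)\Big(\frac{\pi m}{2n}\Big)^2.
\end{align*}
This tends to $1$, so $(\mu_n')$ satisfies (H1) by \eqref{eq:aff}.

Let $\mu_n$ be obtained from $\nu_0$ by the Poisson construction in the proof of Proposition \ref{prop:random}.
The proof of (H1) given there does not use properness.
By \eqref{eq:cap} the sequence $\mu_n\sqcap\mu_n'$ satisfies (H1), and
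$$(\mu_n\sqcap\mu_n')[x]=e^{-r(x)/n}\cos^2\alpha_n(x).$$
This tends to $1$ as $n\to\infty$.
It vanishes at infinity in $x$, since it is zero when $h(x)\geq n$.
So the action is extensively Haagerup, and Theorem \ref{THA} applies.

{\bf The twisted case.}
Put $\beta=r$ if $z$ is eventually periodic and $\beta=r-h$ otherwise.
In both cases $\beta(\sigma x)=\beta(x)-1$ for all but finitely many $x\in X$.
Hence, for each $v$, the cocycle
$$c'(v,x):=c(v,x)+\beta(vx)-\beta(x)$$
vanishes for all but finitely many $x$.
Write $\Ga\rtimes_\theta\Z=\langle\Ga,t\rangle$ with $t\ga t^{-1}=\theta(\ga)$.
For $a\in\oplus_X\Ga$ and $v\in V$ set
$$\hat a(x)=\theta^{\beta(x)}(a(x)),\qquad b_v(x)=t^{c'(v,v^{-1}x)}.$$
The cocycle identity shows that $v\mapsto b_vv$ is a group morphism.
The definition of $c'$ shows that $b_vv$ conjugates $\hat a$ to $\widehat{v\cdot a}$.
So $av\mapsto\hat ab_vv$ embeds $\Ga\wr_X^\theta V$ into $(\Ga\rtimes_\theta\Z)\wr_XV$.

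The Haagerup property passes to extensions with amenable quotient \cite[Chapter 6]{CCJJV01}, and thus to $\Ga\rtimes_\theta\Z$.
The untwisted case now completes the proof of Theorem \ref{THD}(1).
For $z=000\cdots$ this is the main theorem of \cite{Brothier23}.

\subsection{Failure of Property PW}

Assume that $z$ is not eventually periodic and let $\nu$ be an integral depth measure for $V\act X$.
We show that $\nu[y]$ is bounded for $y$ in the infinite set $R$.
By Theorem \ref{THB} and Proposition \ref{prop:convex}, this will finish the proof of Theorem \ref{THD}.

Write $\nu(S)\in\N$ for the mass of the point $S\in\cP^*(X)$, and call $S$ an {\it atom} if $\nu(S)>0$.
Each element of $X$ belongs to finitely many atoms.
For each $v\in V$ we have $\nu(vS)=\nu(S)$ for all but finitely many $S$.

{\bf Claim 1:} If $U,U'$ are disjoint cylinders, then finitely many atoms meet both.

Let $H$ be the subgroup of elements of $V$ supported in $U'$.
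It is isomorphic to $V$ and acts transitively on $X\cap U'$.
Fix a finite symmetric generating set of $H$.
Let $\mathcal T$ be the finite collection of sets $T$ such that $\nu(sT)\neq\nu(T)$ for some generator $s$.

Let $S$ be an atom meeting $U$ and $U'$.
All members of the orbit $HS$ have the same nonempty intersection with $U$.
If $HS$ contains some $T\in\mathcal T$, then $S\cap U=T\cap U$.
Otherwise $\nu$ is constant on $HS$, so $HS$ consists of atoms with a common point and is finite.
Since $H$ has no proper subgroup of finite index, $S$ is then $H$-invariant and contains $X\cap U'$.
In both cases $S$ contains one of finitely many nonempty sets, which proves the claim.

{\bf Claim 2:} We have $\nu(0S)=\nu(1S)=\nu(S)$ for all $S$ outside a finite collection $\cE$.

For $i,j\in\{0,1\}$, some element of $V$ maps $jy$ to $ijy$ for all $y\in\fC$.
This settles the sets $S$ contained in $0\fC$ or in $1\fC$.
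If $S$ meets both halves, then $iS$ meets both $i0\fC$ and $i1\fC$.
By Claim 1, the three masses are zero for all but finitely many such $S$.
This proves the claim.

{\bf End of the proof.}
Let $\cE'$ be the collection of sets $S$ with at least two points such that $wS\in\cE$ for some word $w$.
It is finite, because two distinct sequences have finitely many common prefixes.
If $S\notin\cE'$ has at least two points, then $\nu(wS)=\nu(S)$ for every word $w$.

Take $y=\sigma^kz$ and write $z=wy$.
The map $S\mapsto wS$ injects $[y]$ into $[z]$, so
$$\nu[y]\leq\nu[z]+\sum_{S\in\cE'}\nu(S)+\nu(\{y\}).$$
The singletons $\{\sigma^kz\}$ are pairwise distinct.
By Claim 2, their masses are therefore constant for large $k$.
Hence $\nu[y]$ is bounded on $R$, and $\nu$ is not proper. \qed

\section{Further classes of wreath products with the Haagerup property}\label{sec:ex}

\begin{proof}[Proof of Theorem \ref{THE}]
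Proof of (1).
Let $C$ be the convex subset and suppose that it lies within distance $D$ of $Lo$.
The family $C_{\la L}:=\la C$ is equivariant.
If $d(o,\la C)<R$, then the coset $\la L$ contains an element moving $o$ by less than $R+D$.
There are finitely many such elements, so the family is locally finite and Theorem \ref{THA} applies.

Proof of (2).
Extensive amenability means that the set of finite subsets of $X$ carries an invariant mean giving full weight to each $[x]$ \cite{JMMS18}.
Day's convexity argument turns this mean into a sequence of finitely supported probability measures on finite subsets satisfying (H1) and (H2).
For such measures (H3) is automatic.

Proof of (3).
We check the third condition of Proposition \ref{prop:random}.
Let $\Sigma$ be a basis of $\F$ and fix $0<\ep<1$.
Choose $k$ with $(1-\ep)^k\leq1/2$.
Choose a finite quotient $Q$ of $\F$ whose kernel contains no nontrivial element of length at most $k$.

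{\bf An auxiliary action.}
The Cayley graph of $Q$ has an edge from $q$ to $sq$ for each $(s,q)\in\Sigma\times Q$.
Given a set $D$ of edges, delete them, and complete the result to a Schreier graph $Y_D\supset Q$ of $\F$ by attaching an infinite tree at each missing half-edge.
Let $Y$ be the disjoint union of all the $Y_D$.
The stabilisers of $\F\act Y$ are fundamental groups of finite graphs, so they are finitely generated.
Each of them acts cocompactly on a subtree of the Cayley tree of $\F$.
By (1), Theorem \ref{THA} and Remark \ref{rem:orbits}, the action $\F\act Y$ is extensively Haagerup.

Choose $D$ at random by including each edge independently with probability $\ep$.
Then choose $y$ uniformly in $Q\subset Y_D$.
The law $\rho$ of $y\in Y$ is finitely supported, and $\|s\rho-\rho\|\leq2\ep$ for $s\in\Sigma$.
Independently, take a random subset $B\subset Y$ whose law $\mu$ satisfies (H3) and
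$$\|s\mu-\mu\|\leq\ep\ \text{ for }s\in\Sigma,\qquad\mu[y']\geq1-\ep\ \text{ for }y'\in\supp\rho.$$

{\bf A random subset of $\F$.}
Let $\kappa_\ep$ be the law of
$$K(y,B):=\{w\in\F:\ wy\in B\}.$$
We have $gK(y,B)g'^{-1}=K(g'y,gB)$.
So each standard generator of $\F\times\F$ moves $\kappa_\ep$ by at most $2\ep$.
Moreover, $\kappa_\ep[e]\geq1-\ep$.
As $\ep\to0$ we obtain (H1), and then (H2) by transitivity.

Finally, let $w$ be a reduced word of length greater than $k$.
The first $k$ steps of the path from $q$ to $wq$ in the Cayley graph of $Q$ use $k$ distinct edges.
With probability at least $1/2$, one of these edges lies in $D$.
In that case the corresponding path in $Y_D$ enters an attached tree within $k$ steps.
It never backtracks, so $wy$ is at distance at least $|w|-k$ from $Q$.
Since
$$\kappa_\ep[w]=\sum_{y'\in Y}\rho(y')\,\mu[wy']$$
and $\mu$ satisfies (H3), we conclude that $\limsup_{w\to\infty}\kappa_\ep[w]\leq1/2$.
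The action $\F\times\F\act\F$ is thus extensively Haagerup, and Theorem \ref{THA} applies.
\end{proof}

\end{document}
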